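\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Non-vanishing of Hecke $L$-functions in thin groups of characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any number field, we prove that a positive proportion of the central values $L(\frac12,\chi)$ are non-zero when $\chi$ runs over an arbitrary group of Hecke characters of size at least $C^{2/3+\eps}$, where $C$ bounds the analytic conductor. For the group of all characters to a given modulus, size $C^{1/2+\eps}$ suffices. For Galois orbits and cosets of primitive Dirichlet characters we obtain an explicit proportion, valid for every modulus.
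\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
This paper concerns the non-vanishing of $L(\frac12,\chi)$ as $\chi$ varies in a group of characters whose size is smaller than the conductor by a power. We impose no Diophantine condition on the group.

Fix a number field $F$ of degree $n$. The letter $v$ denotes an infinite place, of local degree $n_v$. A unitary Hecke character has components
\[
\chi_v(y)=|y|^{in_vt_v}(y/|y|)^{l_v},
\]
where $t_v\in\mathbb R$, and $l_v\in\{0,1\}$ or $l_v\in\mathbb Z$ according as $v$ is real or complex. Given positive numbers $T=(T_v)$, we say that $\chi$ has \emph{type at most $T$} if $|t_v|\le T_v$ for all $v$ and $|l_v|\le T_v$ for all complex $v$. For a non-zero integral ideal $\fq$, let $\cG_\fq$ be the group of Hecke characters with conductor dividing $\fq$, normalized by $\sum_v n_vt_v=0$. For a subgroup $X\subset\cG_\fq$, let $X(T)$ be the finite set of its elements of type at most $T$. From now on $T_v\ge1$, and we put
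\[
C=N\fq\prod_v T_v^{n_v},\qquad \cL=\log C .
\]
Up to a constant, $C$ bounds the analytic conductors of the elements of $\cG_\fq(T)$.

\begin{theorem}\label{thm:main}
Let $X$ be a subgroup of $\cG_\fq$ with $|X(T)|\ge C^{\kappa}$, and let $\chi_0$ be any Hecke character with conductor dividing $\fq$ and type at most $T$. Assume one of the following.
\begin{enumerate}
\item $\kappa>2/3$.
\item $\kappa>1/2$ and $X=\cG_\fq$.
\end{enumerate}
Then there are $c,C_0>0$, depending only on $F$ and $\kappa$, such that for $C\ge C_0$
\[
\#\{\chi\in X(T): L(\tfrac12,\chi_0\chi)\ne0\}\ge c\,|X(T)|.
\]
\end{theorem}

For $F=\mathbb Q$ and $T=1$, part (1) covers every coset of at least $q^{\kappa}$ Dirichlet characters modulo $q$. In particular, it applies to the factors of the zeta-function of any abelian field of conductor $q$ and degree at least $q^\kappa$. By \eqref{eq:weyl} below, part (2) applies to every $F$ when $T$ is fixed and $N\fq\to\infty$. If $n\ge3$, it applies whenever the $T_v$ are all equal and $C\to\infty$, and so includes the everywhere unramified Gr\"ossencharacters.

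For primitive Dirichlet characters the proportion can be made explicit.

\begin{theorem}\label{thm:dirichlet}
Fix $2/3<\kappa<1$. Let $\mathcal X$ be one of the following sets of characters modulo $q$.
\begin{enumerate}
\item The Galois orbit $\{\psi^j:(j,m)=1\}$ of a primitive character $\psi$ of order $m\ge q^\kappa$.
\item A coset of a subgroup, consisting of primitive characters, with $|\mathcal X|\ge q^\kappa$.
\end{enumerate}
Then, uniformly in $\mathcal X$ as $q\to\infty$,
\begin{equation}\label{eq:prop}
\#\{\chi\in\mathcal X: L(\tfrac12,\chi)\ne0\}\ge\Big(\frac{2\kappa-1}{2\kappa+1}-o(1)\Big)|\mathcal X|.
\end{equation}
\end{theorem}

If $q$ is prime, \eqref{eq:prop} also holds for every subgroup of order at least $q^\kappa$. Indeed, such a subgroup is cyclic, so all but a proportion $o(1)$ of its elements lie in Galois orbits of characters of order at least $q^{\kappa-\eps}$. The proportion in \eqref{eq:prop} always exceeds $1/7$, and it tends to $1/3$ as $\kappa\to1$.

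The exponent in Theorem \ref{thm:main}(1) cannot be lowered below $1/2$. To see this, let $\psi$ be the canonical character of $\mathbb Q(\sqrt{-7})$, normalized to be unitary. For positive $j\equiv3\pmod 4$ the root number of $\psi^j$ is $-1$ (see \cite{CS}), so one may take $X=\langle\psi^4\rangle$ and $\chi_0=\psi^T$ with $T\equiv 3\pmod 4$. We do not know what happens for arbitrary subgroups when $1/2<\kappa\le2/3$.

\subsection{Related results}
Iwaniec and Sarnak \cite{IS} showed that $L(\frac12,\chi)\ne0$ for at least $\frac13-o(1)$ of the primitive characters modulo $q$. The proportion has since been raised to $\frac5{13}$ for prime $q$ \cite{KMN2} and to $\frac38$ in general \cite{DP}. Subgroups of bounded index were treated by Fouvry, Kowalski and Michel \cite{FKM}.

The work closest to ours is that of Munsch and Shparlinski \cite{MS}, on subgroups of index $d$ modulo a prime $q$. For $d\le q^{1/8-\eps}$ they obtain a proportion $\gg\log\vartheta/\log q$, where $\vartheta$ is the least height of a fraction, not congruent to $1$, on which the subgroup is trivial. This can be as small as $1/\log q$, as it is for Mersenne primes. They obtain a positive proportion in the range $d\le q^{1/6-\eps}$ for \emph{almost all} primes. Our theorems give a positive proportion for \emph{every} modulus, in the range $d\le q^{1/3-\eps}$.

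Khan, Mili\'cevi\'c and Ngo \cite{KMN1} proved the proportion $\frac13$ in Galois orbits when $q$ is a large power of a fixed prime, and treated shorter orbits in that setting too. For prime $q$, Khan \cite{Khan} recently studied the first moment over the generators of the character group. These form one Galois orbit, for which Theorem \ref{thm:dirichlet} gives $\frac13-o(1)$. Galois orbits have also been used for twists of holomorphic cusp forms \cite{Chinta,DK,towers}. There, algebraicity of the central values makes a first moment sufficient. No such algebraicity is available for Dirichlet $L$-functions at $\frac12$.

Over a general number field, Blomer and Brumley \cite{BB} studied families of Hecke characters cut out by a modulus and an archimedean box, and asked about non-vanishing at the central point in such families. Theorem \ref{thm:main}(2) answers this, with our normalization and boxes, whenever the family has size at least $C^{1/2+\eps}$. For imaginary quadratic $F$, Ye and Zhuang \cite{YZ} proved the proportion $\frac13$ for ray class characters. Quadratic fields with fixed $\fq$ lie on the boundary $\kappa=1/2$ and are not covered here; see \cite{Gao,Ji} for recent work on that case.

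\subsection{Initial manipulations}\label{sec:initial}
We may assume $\kappa<1$. Fix $0<\delta<\theta<\kappa-\frac12$ such that
\begin{equation}\label{eq:Lambda}
\Lambda:=1+2\theta+8\delta<2\kappa .
\end{equation}
Throughout, $C$ is large, $\eps>0$ is arbitrarily small and $A$ is arbitrarily large; the last two may change at each occurrence. Implied constants depend only on $F,\kappa,\theta,\delta,\eps,A$ and the function $\Phi$ below. In Theorem \ref{thm:dirichlet} we have $F=\mathbb Q$, $T=1$ and $C=q$.

All ideals $\fa,\fb,\fn,\fp,x$ are coprime to $\fq$. We remove the Euler factors at $\fq$ from $L(s,\chi)$, which does not affect vanishing at $\frac12$. A \emph{fraction} is a fractional ideal $x=\fa\fb^{-1}$, written in lowest terms. Its \emph{height} is $h(x)=N\fa\,N\fb$, and $\omega(x)$ is the number of prime ideals dividing $\fa\fb$. We often use the bound $c^{\omega(x)}\ll_{c,\eps}h(x)^\eps$.

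Let $\mathbf t(\chi)\in\mathbb R^n$ be the vector with coordinates $t_v/T_v$ (all $v$) and $l_v/T_v$ ($v$ complex). It is additive in $\chi$. Cutting $[-1,1]^n$ into cubes of side at most $1/Z$, and taking quotients of characters lying in the same cube, we find that for any $T$ and $Z\ge1$
\begin{equation}\label{eq:doubling}
|X(T)|\ll Z^n|X(T/Z)|.
\end{equation}
Fix a smooth function $0\le\Phi\le1$, supported in $[-1,1]^n$ and equal to $1$ on $[-\frac12,\frac12]^n$. In Theorem \ref{thm:main}, let $\E$ be the average over $\chi_0X$ in which $\chi_0\chi$ has weight $\Phi(\mathbf t(\chi))$. By \eqref{eq:doubling} the total weight is $\asymp|X(T)|$. In Theorem \ref{thm:dirichlet}, let $\E$ be the uniform average over $\mathcal X$; for cosets this is a special case of the previous definition. In both theorems we put
\[
\rho(x)=|\E\,\chi(x)|.
\]

In Appendix \ref{sec:kernel} we construct an even probability density $g$, supported in $[-\delta,\delta]$, whose transform $K(z)=\int g(u)e^{zu}\,du$ satisfies
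\begin{equation}\label{eq:K}
K(z)\ll_\eps J^{(1+\eps)J}|z|^{-J}e^{\delta|\Re z|}\qquad\text{uniformly for integers }J\ge1 .
\end{equation}
With $\widetilde P(z)=K(z)e^{\theta z}/(\theta z^2)$, define
\begin{align}
P(t)&=\frac1{2\pi i}\int_{(1)}\widetilde P(z)e^{-zt}\,dz=\int g(u)\max\Big(0,1-\frac{t-u}{\theta}\Big)du,\label{eq:P}\\
W_y(t)&=\frac1{2\pi i}\int_{(1)}K(z)e^{z(y-t)}\frac{dz}z=\int_{t-y}^\infty g(u)\,du.\label{eq:W}
\end{align}
Then $P(0)=1$, $-1/\theta\le P'\le0$, and $P(t)=0$ for $t\ge\theta+\delta$. Also $W_y(t)=1$ for $t\le y-\delta$, and $W_y(t)=0$ for $t\ge y+\delta$. Our mollifier is
\[
M(\chi)=\sum_{\fb}\frac{\mu(\fb)\chi(\fb)}{\sqrt{N\fb}}P\Big(\frac{\log N\fb}{\cL}\Big).
\]
Let $\E'$ denote $\E$ with the term of any character of the form $|\cdot|^{it}$ replaced by zero. There is at most one such term, and there is none in Theorem \ref{thm:dirichlet}. The Cauchy--Schwarz inequality gives
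\begin{equation}\label{eq:CS}
\E\,1_{L(1/2,\chi)\ne0}\ge\frac{|\E'L(\frac12,\chi)M(\chi)|^2}{\E'|L(\frac12,\chi)M(\chi)|^2}.
\end{equation}

\subsection{Discussion of the proof and organization of the paper}
Both moments in \eqref{eq:CS} lead to sums of the shape $\sum_xD(x)\E\chi(x)$, with $x$ of height at most $C^\Lambda$. The difficulty is that a thin group may be trivial on many fractions of very small height. Without the mollifier these can contribute as much as the diagonal $x=1$.

The mollifier supplies a factor of about $\log N\fp/\cL$ for \emph{each} prime $\fp$ occurring in $x$. Thus for $h(x)\approx C^{1/k}$ we gain $k^{-\omega(x)}$. We prove this in Section \ref{sec:coeff}, using the Fourier-integral treatment of truncated divisor sums in \cite[Appendix D]{GT}. Since $\omega(x)$ is unbounded, we need the very fast decay in \eqref{eq:K}.

Section \ref{sec:fractions} counts the fractions on which the family is nearly trivial. At height about $C$ this is a spacing problem: the determinant formed from two distinct congruent fractions is a non-zero element of $\fq$, so it cannot be small. At height $C^{1/k}$ we multiply $k$ fractions together. This idea is due to Bourgain, Konyagin and Shparlinski \cite{BKS} and is also used in \cite{CG,MS}. For large $k$ it loses a $k$-fold divisor function. The main point of this paper is that the gain $k^{-\omega(x)}$ cancels that loss, uniformly in $k$ (Lemma \ref{lem:product}).

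We prove Theorem \ref{thm:main} in Section \ref{sec:proof}. In Section \ref{sec:dirichlet} we evaluate the diagonal over $\mathbb Q$ and deduce Theorem \ref{thm:dirichlet}.

\section{Fractions of small height, preparatory results}\label{sec:fractions}
\subsection{Spacing the fractions}
We begin with a large sieve inequality for fractions, proved by Gallagher's method \cite{Gallagher}.

\begin{lemma}\label{lem:sieve}
For any set $\mathcal S\subset\cG_\fq(T)$ and any $Y\ge2$,
\[
\sum_{h(x)\le Y}\Big|\sum_{\chi\in\mathcal S}\chi(x)\Big|^2\ll(\log Y)^2(C+Y)|\mathcal S|.
\]
\end{lemma}

\begin{proof}
Split the fractions into $O(\log^2Y)$ blocks $a\le N\fa<2a$, $b\le N\fb<2b$, with $ab\le Y$. By duality it suffices to prove, for coefficients $\alpha_x$ supported on one block, that
\begin{equation}\label{eq:primal}
\sum_{\chi\in\cG_\fq(T)}|S(\chi,0)|^2\ll(C+Y)\sum_x|\alpha_x|^2,\qquad S(\chi,t)=\sum_x\alpha_x\chi(x)\Big(\frac ba Nx\Big)^{-it}.
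\end{equation}

Let $U_\fq$ be the group of finite unit ideles congruent to $1$ modulo $\fq$, and let $\mathcal A=\mathbb A_F^\times/F^\times U_\fq$. The characters of $\mathcal A$ are the $\chi|\cdot|^{it}$ with $\chi\in\cG_\fq$ and $t\in\mathbb R$. We view $x$ as an element of $\mathcal A$, with trivial components at $\fq$ and at infinity. Normalize Haar measure so that $F_\infty^\times\to\mathcal A$ locally preserves measure. The norm-one subgroup of $\mathcal A$ then has volume $\asymp\varphi(\fq)=|(\mathcal O_F/\fq)^\times|$.

Let $\cU=\{y\in F_\infty^\times:|y_v-1|\le c_1/T_v\text{ for all }v\}$, so that $\operatorname{vol}\cU\asymp N\fq/C$. We take $c_1=c_1(F)$ so small that $\cU$ injects into $\mathcal A$, and that $\chi|\cdot|^{it}$ has real part at least $\frac12$ on $\cU$ whenever $\chi\in\cG_\fq(T)$ and $|t|\le1$.

We claim that each point of $\mathcal A$ lies in $O(1+Y/C)$ of the sets $x\,\cU$ with $x$ in the block. Suppose that it lies in $x_j\cU$ for distinct $x_j=\fa_j\fb_j^{-1}$, $j=0,1,\dots$. Then $x_j=(\xi_j)x_0$, where $\xi_j\in F^\times$, $\xi_j\equiv1\pmod\fq$, and $|\xi_j-1|\ll1/T_v$ at every $v$. For $i\ne j$, the difference $\xi_i-\xi_j$ is a non-zero element of $\fq(\fb_i\fb_jx_0)^{-1}$. Hence
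\[
|N(\xi_i-\xi_j)|\ge\frac{N\fq}{8ab}\ge\frac{N\fq}{8Y}.
\]
Divide each of the $n$ real sides of the box containing the $\xi_j$ into $\lceil c_2(Y/C)^{1/n}\rceil$ equal parts. If $c_2$ is large, each of the resulting $O(1+Y/C)$ boxes contains at most one $\xi_j$. This proves the claim.

Plancherel's theorem, applied to $f=\sum_x\alpha_x1_{x\cU}$, now yields
\[
(\operatorname{vol}\cU)^2\sum_{\chi\in\cG_\fq(T)}\int_{-1}^1|S(\chi,t)|^2dt\ll\varphi(\fq)\|f\|_2^2\ll\varphi(\fq)\Big(1+\frac YC\Big)\operatorname{vol}\cU\sum_x|\alpha_x|^2 .
\]
The same bound holds for $\partial_tS$, because $|\log(\frac baNx)|\le\log2$. Since $|S(\chi,0)|^2\ll\int_{-1}^1(|S|^2+|\partial_tS|^2)\,dt$, we obtain \eqref{eq:primal}.
\end{proof}

\subsection{Reducing to Bohr sets}
For a subgroup $X\subset\cG_\fq$ and $Z\ge1$, let
\[
\cB(Z)=\{x:|\arg\psi(x)|\le\pi/3\text{ for all }\psi\in X(T/Z)\}.
\]

\begin{lemma}\label{lem:bohr}
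\begin{enumerate}
\item For the average over $\chi_0X$, we have $\rho(x)\ll\sum_{j\ge0}2^{-j(n+1)}1_{\cB(2^j)}(x)$.
\item A product of $k$ elements of $\cB(Z)$ lies in $\cB(kZ)$.
\item For $Y\ge2$, we have $\#\{x\in\cB(Z):h(x)\le Y\}\ll Z^n(\log Y)^2(C+Y)/|X(T)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x\notin\cB(Z)$, then some $\psi\in X(T/Z)$ has $|\psi(x)-1|>1$. Write $w(\chi)=\Phi(\mathbf t(\chi))$ and $\nabla w(\chi)=w(\chi\psi^{-1})-w(\chi)$. Then
\[
(\psi(x)-1)^{n+1}\sum_{\chi\in X}w(\chi)\chi(x)=\sum_{\chi\in X}\nabla^{n+1}w(\chi)\,\chi(x)\ll Z^{-n-1}|X((n+2)T)|.
\]
By \eqref{eq:doubling} this gives $\rho(x)\ll Z^{-n-1}$. Now consider the least $j$ with $x\in\cB(2^j)$. If there is none, then $\rho(x)=0$.

(2) Let $\psi\in X(T/(kZ))$ and $x\in\cB(Z)$. For $1\le j\le k$ we have $\psi^j\in X(T/Z)$, and so $|\arg\psi(x)^j|\le\pi/3$. Induction on $j$ shows that $j|\arg\psi(x)|\le\pi/3$. Hence $|\arg\psi(x)|\le\pi/(3k)$, and the assertion follows.

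(3) For $\mathcal S=X(T/Z)$ and $x\in\cB(Z)$ we have $|\sum_{\psi\in\mathcal S}\psi(x)|\ge|\mathcal S|/2$. Apply Lemma \ref{lem:sieve} and \eqref{eq:doubling}.
\end{proof}

\subsection{Multiplying the fractions}
The next lemma is a weighted form of the product set estimates in \cite{BKS,Cilleruelo,MS}.

\begin{lemma}\label{lem:product}
Uniformly for integers $k\ge1$, $Z\ge1$ and $Y\ge2$,
\[
\sum_{\substack{x\in\cB(Z)\\h(x)\le Y}}(2k)^{-\omega(x)}\ll Z^nY^\eps\Big(\frac{C+Y^k}{|X(T)|}\Big)^{1/k}.
\]
\end{lemma}

\begin{proof}
Colour each prime ideal of norm at most $Y$ red or blue, independently and uniformly at random. Call $x$ \emph{good} if its numerator has only red prime factors and its denominator only blue ones. This happens with probability $2^{-\omega(x)}$. So for some colouring, the sum in the lemma is at most
\[
\Sigma=\sum_{\substack{x\in\cB(Z)\text{ good}\\h(x)\le Y}}k^{-\omega(x)}.
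\]
No cancellation occurs in a product of good fractions, and a good fraction $\fa\fb^{-1}$ is determined by $\fa\fb$. By Lemma \ref{lem:bohr}(2),
\[
\Sigma^k\le\sum_{\substack{\fa\fb^{-1}\in\cB(kZ)\\N(\fa\fb)\le Y^k}}\beta_k(\fa\fb),\qquad\beta_k(\fn)=\sum_{\fn_1\cdots\fn_k=\fn}k^{-\omega(\fn_1)-\dots-\omega(\fn_k)},
\]
where $\fa\fb^{-1}$ is in lowest terms. The function $\beta_k$ is multiplicative, and for $0<u<1$
\[
\sum_{j\ge0}\beta_k(\fp^j)u^j=\Big(1+\frac{u}{k(1-u)}\Big)^k\le e^{u/(1-u)}.
\]
The choice $u=2^{-\eps}$ gives $\beta_k(\fp^j)\ll_\eps N\fp^{j\eps}$. Hence $\beta_k(\fn)\ll_\eps N\fn^{2\eps}$, \emph{uniformly in $k$}. By Lemma \ref{lem:bohr}(3),
\[
\Sigma^k\ll Y^{2k\eps}(kZ)^n(k\log Y)^2\,\frac{C+Y^k}{|X(T)|},
\]
and it remains to take $k$-th roots.
\end{proof}

\subsection{Summing over heights}
Put $T_{\max}=\max_vT_v$. We shall use the estimate
\begin{equation}\label{eq:weyl}
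|\cG_\fq(T)|\asymp\varphi(\fq)\,T_{\max}^{-1}\prod_vT_v^{n_v}.
\end{equation}
To verify it, note that $\cG_{(1)}$ has index $\varphi(\fq)$ in $\cG_\fq$. By the unit theorem and the finiteness of the class group, the parameters $(t_v)_v,(l_v)_{v\text{ complex}}$ map $\cG_{(1)}$, with finite kernel, onto a full lattice in the hyperplane $\sum n_vt_v=0$. Each coset maps onto a translate of this lattice. Our box meets the hyperplane in a convex set of volume $\asymp T_{\max}^{-1}\prod T_v^{n_v}$. This proves \eqref{eq:weyl} when all $T_v$ exceed a suitable constant, and \eqref{eq:doubling} removes that condition.

\begin{lemma}\label{lem:key}
For each of the families in Theorems \ref{thm:main} and \ref{thm:dirichlet}, there is $\eta=\eta(\kappa,\Lambda)>0$ such that
\[
\sum_{1<h(x)\le C^\Lambda}\frac{\rho(x)}{h(x)^{1/2-\eta}}\Big(\frac{\log h(x)}{\cL}\Big)^{\omega(x)}\ll\cL^{-\eta}.
\]
\end{lemma}

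\begin{proof}
Fix $\tau$ with $\Lambda/2<\tau<\kappa$. If $\kappa>2/3$, we also require $\tau>2(1-\kappa)$. Let
\[
S(Y)=\sum_{Y/2<h(x)\le Y}\rho(x)\Big(\frac{\log h(x)}{\cL}\Big)^{\omega(x)}.
\]
We shall show that, for some $0<\eta<1/6$,
\begin{equation}\label{eq:SY}
S(Y)\ll Y^{1/2-3\eta}(\log\cL)^n\qquad(2\le Y\le C^{2\tau}).
\end{equation}
Summing dyadically, the terms of the lemma with $h(x)>\cL$ then contribute $O(\cL^{-2\eta}(\log\cL)^n)$. There are $O(j^\eps)$ fractions of height $j$, and $\omega(x)\ge1$ when $h(x)>1$. So the terms with $1<h(x)\le\cL$ contribute $O(\cL^{-1/2+\eta+\eps})$. Thus \eqref{eq:SY} implies the lemma.

\emph{Cosets with $\kappa>2/3$.} Write $Y=C^\lambda$, and let $k$ be the least positive integer with $k\lambda\ge\tau$. Since $\lambda\le2\tau$, we have $\tau\le k\lambda\le2\tau<2$. For $h(x)\le Y$ it follows that
\[
\Big(\frac{\log h(x)}\cL\Big)^{\omega(x)}\le\Big(\frac2k\Big)^{\omega(x)}\ll Y^\eps(2k)^{-\omega(x)}.
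\]
Lemmas \ref{lem:bohr}(1) and \ref{lem:product} therefore give
\begin{equation}\label{eq:coset}
S(Y)\ll Y^\eps\Big(\frac{C+Y^k}{C^\kappa}\Big)^{1/k}\ll Y^{(1-\kappa)/\tau+\eps}+Y^{1-\kappa/(2\tau)+\eps}.
\end{equation}
By the choice of $\tau$, both $(1-\kappa)/\tau$ and $1-\kappa/(2\tau)$ are less than $\frac12$.

\emph{Galois orbits.} If $\psi(x)$ has order $r$, then $\E\chi(x)=\mu(r)/\varphi(r)$. In that case $x$ lies in the set $\cB(1)$ attached to the group $\langle\psi^r\rangle$, which has order $m/r\ge C^\kappa/r$. Applying Lemma \ref{lem:product} to each of these groups, we obtain \eqref{eq:coset} with the extra factor
\[
\sum_{r\mid m}\frac{\mu^2(r)r^{1/k}}{\varphi(r)}=\frac m{\varphi(m)}\prod_{p\mid m}\Big(1+\frac{p^{1/k}-1}p\Big)\le\frac m{\varphi(m)}\,e^{\omega(m)/k}.
\]
Here we used $p^{1/k}-1\le(p-1)/k$. Since $m\le C$ and $C^{1/k}\le Y^{1/\tau}$, this factor is $O(Y^\eps\log\cL)$.

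\emph{The case $X=\cG_\fq$ with $\kappa>1/2$.} We have $(\log h(x)/\cL)^{\omega(x)}\le2^{\omega(x)}\ll Y^\eps$. If $Y\ge C$, parts (1) and (3) of Lemma \ref{lem:bohr} give
\[
S(Y)\ll Y^{1+\eps}C^{-\kappa}\le Y^{1-\kappa/(2\tau)+\eps}.
\]
If $Y<C$, let $\lambda\in[0,1]$ be minimal such that $C':=N\fq\prod_vT_v^{\lambda n_v}\ge Y$. Then $C^\lambda\le Y$. Replacing $T$ by $(T_v^\lambda)$ can only enlarge $\cB(Z)$, so we may apply Lemma \ref{lem:bohr}(3) with these smaller parameters. By \eqref{eq:weyl},
\[
S(Y)\ll Y^\eps\frac{C'}{|\cG_\fq((T_v^\lambda))|}\ll Y^\eps\frac{N\fq}{\varphi(\fq)}T_{\max}^\lambda .
\]
The hypothesis $|\cG_\fq(T)|\ge C^\kappa$ and \eqref{eq:weyl} give $T_{\max}\ll C^{1-\kappa}$. Also $N\fq/\varphi(\fq)\ll(\log\cL)^n$. Hence $S(Y)\ll Y^{1-\kappa+\eps}(\log\cL)^n$, which completes the proof of \eqref{eq:SY}.
\end{proof}

\section{Estimation of the mollified coefficients}\label{sec:coeff}
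For $\mathbf z=(z_1,\dots,z_4)$ with all $\Re z_j\ge1$, put $R=\sum_j|z_j|$ and
\[
f_{z,z'}(\fn)=\sum_{\fa\fb=\fn}\frac{\mu(\fb)}{N\fa^{z/\cL}N\fb^{z'/\cL}},\qquad
Z_x(\mathbf z)=\sum_{\fn_1\fn_2^{-1}=x}\frac{f_{z_1,z_3}(\fn_1)f_{z_2,z_4}(\fn_2)}{\sqrt{N\fn_1N\fn_2}}.
\]
The series converges absolutely. We call a complex measure $\sigma$ on such $\mathbf z$ \emph{tame} if, for every $\eps>0$,
\[
\int R^J\,|d\sigma|\ll_\eps J^{(1+\eps)J}\qquad\text{uniformly for }J\ge1 .
\]
By \eqref{eq:K}, the measure $|K(z)||dz|$ on the line $\Re z=1$ has moments of this size. Consequently $\sigma$ is tame if it is bounded by a constant times a product of finitely many such measures, with each $z_j$ a sum of some of the variables or their conjugates.

\begin{lemma}\label{lem:coeff}
Let $\sigma$ be tame, and define
\[
D(x)=\int Z_x(\mathbf z)\,d\sigma,\qquad D_1(\fn)=N\fn^{-1/2}\int f_{z_1,z_3}(\fn)\,d\sigma .
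\]
Then $Z_1(\mathbf z)\ll R^4$ and $D(1)\ll1$. For $x\ne1$ we have
\begin{equation}\label{eq:Dbound}
D(x)\ll h(x)^{-1/2+\eps}\Big(\frac{\log h(x)}\cL\Big)^{\omega(x)}.
\end{equation}
The same bound holds for $D_1$ on integral ideals $x\ne1$.
\end{lemma}

\begin{proof}
Let $\Delta_\fp=\min(2,R\log N\fp/\cL)$. For $j\ge1$ and $(z,z')=(z_1,z_3)$ or $(z_2,z_4)$, we have
\begin{equation}\label{eq:flocal}
f_{z,z'}(\fp^j)=N\fp^{-(j-1)z/\cL}\big(N\fp^{-z/\cL}-N\fp^{-z'/\cL}\big),\qquad|f_{z,z'}(\fp^j)|\le N\fp^{-1/\cL}\Delta_\fp .
\end{equation}
Write $x=\fa\fb^{-1}$, $h=h(x)$ and $\omega=\omega(x)$. Then $\fn_1=\fa\fn$ and $\fn_2=\fb\fn$ with $\fn$ integral. Expanding the sum over $\fn$ as an Euler product, we get
\[
|Z_x(\mathbf z)|\le h^{-1/2}\prod_\fp\Big(1+\frac{\Delta_\fp^2N\fp^{-2/\cL}}{N\fp-1}\Big)\prod_{\fp\mid\fa\fb}3\Delta_\fp .
\]
Consider the logarithm of the first product. By Mertens' estimates for $F$, the primes with $N\fp\le e^{\cL/R}$ contribute $O(1)$, and the others contribute at most $4\log R+O(1)$. So this product is $O(R^4)$, which proves the assertions for $x=1$.

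For $x\ne1$, the inequality of arithmetic and geometric means gives $\prod_{\fp\mid\fa\fb}\log N\fp\le(\log h/\omega)^\omega$. Therefore
\[
D(x)\ll h^{-1/2}\Big(\frac{3\log h}{\omega\cL}\Big)^\omega\int R^{\omega+4}\,|d\sigma|\ll h^{-1/2}\Big(\frac{\log h}\cL\Big)^\omega3^\omega\omega^{\eps\omega}.
\]
There are at most $ny$ prime ideals of norm at most $y$, so $h\ge\omega!/n^\omega\ge(\omega/en)^\omega$. Thus $3^\omega\omega^{\eps\omega}\ll h^{2\eps}$, and \eqref{eq:Dbound} follows. For $D_1$ the argument is the same, with the first product absent.
\end{proof}

Together, Lemmas \ref{lem:key} and \ref{lem:coeff} show that
\begin{equation}\label{eq:offdiag}
\sum_{h(x)\le C^\Lambda}D(x)\,\E\chi(x)=D(1)+O(\cL^{-\eta}),
\end{equation}
and likewise for $D_1$.

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}
We need approximations to $L(\frac12,\chi)$ whose coefficients do not depend on the conductor or the gamma factors of $\chi$. Let
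\[
B_y(s,\chi)=\sum_\fa\frac{\chi(\fa)}{N\fa^{1/2+s}}W_y\Big(\frac{\log N\fa}\cL\Big).
\]
Let $\nu$ be the sum of a unit mass at $0$ and the measure $|K(z)||dz|$ on $\Re z=1$.

\begin{lemma}\label{lem:afe}
Suppose that $\chi$ has conductor dividing $\fq$, has type at most $2T$, and is not of the form $|\cdot|^{it}$. Then
\begin{align}
L(\tfrac12,\chi)&=B_{1+2\delta}(0,\chi)+O(C^{-A}),\label{eq:afe1}\\
|L(\tfrac12,\chi)|^2&\ll\int|B_{1/2+2\delta}(z/\cL,\chi)|^2\,d\nu(z)+C^{-A}.\label{eq:afe2}
\end{align}
\end{lemma}

\begin{proof}
The function $L(s,\chi)$ is entire. By Hecke's functional equation \cite[Chapter 5]{IK}, we have $L(\frac12+s,\chi)=\gamma(s)L(\frac12-s,\bar\chi)$ with $\gamma$ holomorphic in $\Re s<\frac12$. We claim that
\begin{equation}\label{eq:gamma}
\gamma(s)\ll_A\big(C(1+|s|)^n\big)^{|\Re s|}\qquad(-A\le\Re s\le0).
\end{equation}
Let $\mathfrak f$ be the conductor of $\chi$. For the primitive $L$-function, Stirling's formula gives \eqref{eq:gamma} with $C$ replaced by $N\mathfrak f\prod T_v^{n_v}$. Each prime dividing $\fq$ but not $\mathfrak f$, of norm $N$ say, contributes a further factor of modulus
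\[
\frac{|1-ay|}{|1-a/y|}\le1+\frac{|a|}{1-|a|}\Big(y-\frac1y\Big),\qquad |a|=N^{-1/2},\quad y=N^{|\Re s|}.
\]
This is at most $y$ if $N\ge9$, and is $O(y)$ for the boundedly many other primes. The product of these factors is therefore $O((N\fq/N\mathfrak f)^{|\Re s|})$, which proves \eqref{eq:gamma}.

Inserting \eqref{eq:W} and shifting the contour past $s=0$, we obtain
\begin{equation}\label{eq:shift}
B_y(0,\chi)=L(\tfrac12,\chi)+\frac1{2\pi i}\int_{(-A)}\gamma(s)L(\tfrac12-s,\bar\chi)K(s\cL)C^{sy}\,\frac{ds}s .
\end{equation}
By \eqref{eq:K} and \eqref{eq:gamma}, the integral is $O(C^{A(1+\delta-y)})$. Taking $y=1+2\delta$ proves \eqref{eq:afe1}.

Next take $y=\frac12+2\delta$. On the line $\Re s=-A$ we have
\[
L(\tfrac12-s,\bar\chi)=B_y(-s,\bar\chi)+O\big(C^{-(1/2+\delta)(A-1/2)}\big),
\]
and the error term contributes $O(C^{1-2A\delta})$ to \eqref{eq:shift}. In the remaining integral we move to the line $s=-z/\cL$ with $\Re z=1$, on which $\gamma(s)\ll|z|$. Since $|B_y(z/\cL,\bar\chi)|=|B_y(\bar z/\cL,\chi)|$, this gives
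\[
|L(\tfrac12,\chi)|\ll\int|B_y(z/\cL,\chi)|\,d\nu(z)+C^{-A}.
\]
The Cauchy--Schwarz inequality now yields \eqref{eq:afe2}.
\end{proof}

\begin{lemma}\label{lem:first}
For each of the families in Theorems \ref{thm:main} and \ref{thm:dirichlet},
\[
\E'L(\tfrac12,\chi)M(\chi)=1+O(\cL^{-\eta}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:P} and \eqref{eq:W}, we have $B_{1+2\delta}(0,\chi)M(\chi)=\sum_\fn D_1(\fn)\chi(\fn)$, with $D_1$ as in Lemma \ref{lem:coeff} for a tame measure. (The unused variables $z_2,z_4$ may be set equal to $z_1,z_3$.) Here $D_1(1)=W_{1+2\delta}(0)P(0)=1$, and $D_1$ is supported on $N\fn\le C^{1+\theta+4\delta}$. By \eqref{eq:offdiag}, the average of this polynomial under $\E$ is $1+O(\cL^{-\eta})$.

The polynomial is trivially $O(C^{\Lambda/2})$. So passing from $\E$ to $\E'$ costs $O(C^{\Lambda/2-\kappa})$, which is acceptable by \eqref{eq:Lambda}. Finally, apply \eqref{eq:afe1} and the bound $M(\chi)\ll C$.
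\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $y=\frac12+2\delta$. The functions $P$ and $W_y$ are real, so \eqref{eq:P} and \eqref{eq:W} give
\[
\int|B_y(z/\cL,\chi)M(\chi)|^2\,d\nu(z)=\sum_xD(x)\chi(x),
\]
where
\[
D(x)=\frac1{(2\pi i)^4}\int\!\!\int_{(1)^4}Z_x(z+w_1,\bar z+w_2,z_3,z_4)\prod_{j=1}^2\frac{K(w_j)e^{yw_j}\,dw_j}{w_j}\prod_{j=3}^4\widetilde P(z_j)\,dz_j\,d\nu(z).
\]
The underlying measure is tame. The polynomial $B_yM$ has length at most $C^{1/2+\theta+4\delta}$, so $D$ is supported on $h(x)\le C^\Lambda$. By \eqref{eq:afe2}, positivity, \eqref{eq:offdiag} and Lemma \ref{lem:coeff},
\[
\E'|L(\tfrac12,\chi)M(\chi)|^2\ll\sum_xD(x)\,\E\chi(x)+C^{-A}\ll1 .
\]
With Lemma \ref{lem:first} and \eqref{eq:CS}, this shows that $\E\,1_{L(1/2,\chi)\ne0}\gg1$. The weights defining $\E$ are at most $1$, are supported on $\chi_0X(T)$, and have sum $\gg|X(T)|$. The theorem follows.
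\end{proof}

\section{Primitive Dirichlet characters}\label{sec:dirichlet}
We now take $F=\mathbb Q$ and $\cL=\log q$. The characters in a Galois orbit all have the same parity. A coset containing both parities is a union of two cosets, one even and one odd, each of half the size. After decreasing $\kappa$ by an arbitrarily small amount, we may therefore assume that $\chi(-1)=(-1)^l$ for all $\chi\in\mathcal X$, with $l\in\{0,1\}$ fixed.

\begin{lemma}\label{lem:second}
As $q\to\infty$, we have
\[
\E|L(\tfrac12,\chi)M(\chi)|^2=1+\int_0^\infty P'(t)^2\,dt+o(1).
\]
\end{lemma}

\begin{proof}
Let $G(s)=\Gamma(\frac14+\frac{l+s}2)^2/\Gamma(\frac14+\frac l2)^2$. By the functional equation, the entire function
\[
(q/\pi)^sG(s)L(\tfrac12+s,\chi)L(\tfrac12+s,\bar\chi)
\]
is even. Integrating it against $K(s\cL)\,ds/s$ gives
\[
|L(\tfrac12,\chi)|^2=2\sum_{a_1,a_2}\frac{\chi(a_1)\bar\chi(a_2)}{\sqrt{a_1a_2}}V(a_1a_2),\qquad
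V(y)=\frac1{2\pi i}\int_{(1)}G\Big(\frac z\cL\Big)\Big(\frac q{\pi y}\Big)^{z/\cL}K(z)\frac{dz}z .
\]
Hence $|L(\frac12,\chi)M(\chi)|^2=\sum_xD(x)\chi(x)$, where now
\begin{equation}\label{eq:Dq}
D(x)=\frac2{(2\pi i)^3}\int_{(1)^3}G\Big(\frac z\cL\Big)\Big(\frac q\pi\Big)^{z/\cL}K(z)\widetilde P(z_3)\widetilde P(z_4)Z_x(z,z,z_3,z_4)\,\frac{dz}z\,dz_3\,dz_4 .
\end{equation}
As $G(z/\cL)\ll1$ on $\Re z=1$, the measure here is tame. Shifting the contour to the right shows that $V(y)\ll(q^{1+\delta}/y)^A$. The condition $h(x)>q^\Lambda$ forces $a_1a_2>q^{1+6\delta}$, so such $x$ contribute $O(q^{-A})$ in total. By \eqref{eq:offdiag}, the average in the lemma is $D(1)+o(1)$.

To evaluate $D(1)$, fix $z,z_3,z_4$ and put $e_j(p)=p^{-z/\cL}-p^{-z_j/\cL}$. By \eqref{eq:flocal},
\[
Z_1(z,z,z_3,z_4)=\prod_{p\nmid q}\Big(1+\frac{e_3(p)e_4(p)}{p-p^{-2z/\cL}}\Big).
\]
We have $e_j(p)\ll\min(1,\log p/\cL)$ and $\sum_{p\mid q}(\log p)^2/p\ll\cL$. The product is therefore
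\[
\exp\Big(\sum_p\frac{e_3(p)e_4(p)}p+o(1)\Big),
\]
with the sum running over all primes. Recall that $\sum_pp^{-1-w}=-\log w+c_0+o(1)$, for a constant $c_0$, as $w\to0$ with $\Re w>0$. It follows that
\[
Z_1(z,z,z_3,z_4)\longrightarrow\frac{(z+z_3)(z+z_4)}{2z(z_3+z_4)}\qquad(q\to\infty).
\]
The bound $Z_1\ll R^4$ allows us to pass to the limit in \eqref{eq:Dq} by dominated convergence. The integral over $z$ then becomes
\[
\frac1{2\pi i}\int_{(1)}K(z)e^z\frac{(z+z_3)(z+z_4)}{z^2(z_3+z_4)}\,dz=1+\frac{z_3z_4}{z_3+z_4}.
\]
Here we moved the contour far to the left, which is permitted by \eqref{eq:K} since $\delta<1$, and used $K(0)=1$ and $K'(0)=0$ at the double pole. Writing $(z_3+z_4)^{-1}=\int_0^\infty e^{-(z_3+z_4)t}\,dt$ and applying \eqref{eq:P}, we conclude that $D(1)\to P(0)^2+\int_0^\infty P'(t)^2\,dt$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
Since $-1/\theta\le P'\le0$ and $P(0)=1$, we have $\int_0^\infty P'(t)^2\,dt\le1/\theta$. By \eqref{eq:CS} and Lemmas \ref{lem:first} and \ref{lem:second}, the proportion of $\chi\in\mathcal X$ with $L(\frac12,\chi)\ne0$ is at least $\theta/(1+\theta)-o(1)$. Condition \eqref{eq:Lambda} can be met for any $\theta<\kappa-\frac12$ by taking $\delta$ small. Letting $\theta\to\kappa-\frac12$ gives \eqref{eq:prop}.
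\end{proof}

\appendix
\section{The smoothing kernel}\label{sec:kernel}
We use a classical construction going back to Ingham \cite{Ingham}. Let $a_j=c/(j\log^2(j+1))$, with $c>0$ chosen so that $\sum_{j\ge1}a_j=\delta$. Let $g$ be the infinite convolution of the uniform probability densities on the intervals $[-a_j,a_j]$. Then $g$ is even, is supported in $[-\delta,\delta]$, and
\[
K(z)=\prod_{j\ge1}\frac{\sinh(a_jz)}{a_jz}.
\]
We have $|\sinh w/w|\le e^{|\Re w|}\min(1,1/|w|)$. Using the second bound in the minimum for the first $J$ factors, and the first bound for the rest, we obtain
\[
|K(z)|\le e^{\delta|\Re z|}\Big(\frac{J\log^2(J+1)}{c|z|}\Big)^J .
\]
This implies \eqref{eq:K}.

\end{document}
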